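\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Alt}{\mathrm{A}}
\newcommand{\GFP}{\mathrm{GFP}^{+}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dn}{{\downarrow}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\avg}{avg}

\title{Independence without Signaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the power of partially ordered quantifiers and IF prefixes when
they are interpreted by independence atoms that exclude all signaling. The
resulting sentences have the expressive power of positive greatest fixed point
logic. Our main results concern the probabilistic version. For every fixed
prefix the optimal probability of winning can be approximated in NC. Hence
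non-signaling proof systems with any constant number $k\ge2$ of provers, and any
inverse polynomial gap, accept exactly PSPACE. This was known for two provers,
and for more provers under a restriction on the soundness error. For growing $k$
we show that $k$ provers correspond to alternating time $n^{k^{\Theta(1)}}$ in
polynomial space. The method also shows that refereed games with a constant
number of rounds accept exactly PSPACE, a case left open by Feige and Kilian.
\end{abstract}

There are two reasons for calling a choice independent of a piece of
information. The choice may be computed by a function that does not have this
information among its arguments, or it may merely reveal nothing about it. The
usual semantics of partially ordered quantifiers and of independence friendly
(IF) logic rests on the first reason. Gr\"adel and V\"a\"an\"anen \cite{GV} gave
the second a logical form. A team, that is, a set of assignments, satisfies their
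atom $\vec y\ \bot_{\vec x}\ \vec z$ if any values of $\vec y$ and $\vec z$ that
occur in it with the same value of $\vec x$ also occur together with that value.
They proposed to interpret IF logic by such atoms, in order to keep the
existential player from signaling to herself.

We ask what can be expressed (Theorem~\ref{logic}) and what can be verified
(Theorem~\ref{main}) when this idea is carried through. To exclude signaling
altogether, her moves must reveal nothing even when several of them are taken
together. We therefore use one atom for each set of universal variables.

\begin{definition}\label{prefix}
A {\em prefix} consists of universal variables $x=(x_1,\dots,x_k)$, called
questions, existential variables $y=(y_1,y_2,\dots)$, finite in number and called
answers, and sets $I_j\subseteq[k]=\{1,\dots,k\}$ listing the questions visible to
$y_j$. For $U\subseteq[k]$ let
\[ x_U=(x_i: i\in U),\qquad y_U=(y_j: I_j\subseteq U). \]
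A team is {\em non-signaling} if $x$ takes all possible values in it and it
satisfies $y_U\ \bot_{x_U}\ x$ for every $U$. A sentence made of a prefix and a
first order matrix $\phi(x,y)$ is {\em true without signaling} if some
non-signaling team consists of assignments satisfying $\phi$.
\end{definition}

In a prenex IF sentence, $I_j$ lists the universal variables that precede $y_j$
and are not under its slash. In a Henkin prefix the variables are divided into
rows, and an answer sees the questions of its own row. If we allow only one
assignment for each value of $x$, Definition~\ref{prefix} gives back Skolem
functions, and with them NP-complete problems \cite{BG}.

The signaling sentence $\forall x\exists y\exists z/x\,(z=x)$ of Hodges
\cite{Hodges} now fails in every structure with two or more elements. On the
other hand, in the two-element field the sentence
\[ \begin{pmatrix}\forall x&\exists y\\ \forall u&\exists v\end{pmatrix}
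   \ y+v=xu \]
has no Skolem functions but is true without signaling. The team of all solutions,
which is the support of the Popescu--Rohrlich box \cite{PR}, is a witness. In
\cite{GV} this prefix is rendered as
$\forall x\exists y\forall u\exists v\,(v\ \bot_u\ x\wedge\phi)$. That formula
has the Skolem meaning when a quantifier picks a single value, as it does there.
It has our meaning when a quantifier may pick a set of values, as in the lax
semantics of \cite{Gal}. Independence atoms were used to describe the
non-signaling condition of physics in \cite{APV}.

Probabilistic independence lets us also ask how nearly true a sentence is.

\begin{definition}
A {\em game} over a prefix consists of finite ranges for the variables, a
distribution $\pi(x)$ and a payoff $V(x,y)\in[0,1]$. A {\em strategy} is a family
of distributions $P(y\mid x)$. It is {\em non-signaling} if for every $U$ the
distribution of $y_U$ depends only on $x_U$. The {\em value} $\omega$ of the game
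is the maximum of $\sum_{x,y}\pi(x)V(x,y)P(y\mid x)$ over such strategies.
\end{definition}

The support of a non-signaling strategy is a non-signaling team. A sentence, a
finite structure and a distribution $\pi$ give a game in which $V$ is the truth
value of the matrix.

We begin with exact truth. Let $\GFP$ be the logic in which greatest fixed points
occur only positively. Galliani and Hella \cite{GH} proved that its sentences
have the same power as those of inclusion logic.

\begin{theorem}\label{logic}
On structures with at least two elements, sentences interpreted without signaling
define exactly the classes definable in $\GFP$. Henkin prefixes with two rows
suffice. Moreover, the sentence can be chosen so that it is true in a finite
structure if and only if its value for uniform $\pi$ is $1$.
\end{theorem}

\begin{proof}
A nonempty relation $R(x,y)$ is a non-signaling team for $\phi$ if and only if
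all its tuples satisfy
\[ \phi(x,y)\wedge\bigwedge_U\forall x'\big(x'_U=x_U\to
   \exists y'(y'_U=y_U\wedge R(x',y'))\big). \]
So truth without signaling says that the greatest fixed point of this formula is
nonempty.

Conversely, by the usual normal form (see \cite{Imm,GH}), a sentence of $\GFP$
says that the greatest fixed point of some first order formula $\psi$, positive
in $R$, is nonempty. Consider the evaluation game of $\psi$ in negation normal
form, as in \cite{Gr}. From an atom $R\vec t$ the play returns to $\psi$ with the
values of $\vec t$. Other literals belong to the verifier, with a loop if true
and no move if false. The fixed point is nonempty if and only if the verifier can
keep the play going forever from some position for $\psi$.

Code positions by tuples of one length, naming subformulas by equality types and
leaving some types unused. Let $\theta(v,c,w)$ be a first order formula saying
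that $v$ and $w$ are positions and that:
\begin{itemize}
\item if $c$ is not a position, then $w$ is a position for $\psi$;
\item if the falsifier can move from $v$ to $c$, then $w=c$;
\item in all other cases there is a move from $v$ to $w$.
\end{itemize}
Our sentence then holds if and only if there is a set $W$ of tuples with
\begin{equation}\label{trap}
W\ne\emptyset\quad\text{and}\quad
\forall v\in W\ \forall c\ \exists w\in W\ \theta(v,c,w).
\end{equation}
We claim that this is expressed by
\[ \begin{pmatrix}\forall i,c&\exists v,w,z\\ \forall j,t&\exists u\end{pmatrix}
 \Big(\theta(v,c,w)\wedge(ij=0\to u=v)\wedge(ij=1\wedge z=t\to u=w)\Big), \]
where $i,j$ are bits, each coded by two variables, and the other letters are
tuples.

Given a non-signaling team, let $W$ be the set of values of $v$ that occur with a
fixed first question $(0,c_0)$. Since $u=v$ there, $W$ is the set of possible
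answers to every second question. Let $v\in W$ and let $c$ be given. The answer
$u=v$ occurs with the questions $(1,c),(0,t)$, accompanied by some $(v,w,z)$
with $\theta(v,c,w)$. The same $(v,w,z)$ occurs with the questions $(1,c),(1,z)$,
and there $u=w$. Hence $w\in W$.

Given $W$ as in (\ref{trap}), take all assignments that satisfy the matrix and
have $u,v,w\in W$. Whatever the second question, the first row can give every
answer with $v,w\in W$ and $\theta(v,c,w)$. The second row can always give every
$u\in W$, since we may take $z\ne t$. So this team is non-signaling.

If the structure is finite, choose $v\in W$ and the tuple $z$ uniformly and
independently, and let $w\in W$ be a fixed witness for $v,c$. If $ij=0$, put
$u=v$. If $ij=1$, put $u=w$ on the event $z=t$. This event has probability at
most $1/|W|$, so $u$ can be drawn outside it in such a way that $u$ is uniform on
$W$. We get a non-signaling strategy that always wins. Conversely, the support of
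such a strategy witnesses truth.
\end{proof}

By the theorems of Immerman and Vardi \cite{Imm,Vardi} we obtain:

\begin{corollary}
Sentences without signaling are equivalent to least fixed point logic on finite
structures, and capture polynomial time on ordered ones.
\end{corollary}

Thus deciding whether a game has value $1$ is P-complete, as is known in another
form from \cite{IKW}. For Skolem functions the hardness of exact truth carries
over to approximate truth, by the PCP theorem \cite{ALMSS}. Does the same happen
here?

This question has a history in complexity theory, where the rows of a Henkin
prefix are called provers and the game has exponential size. A probabilistic
polynomial time verifier, on an input of length $n$, sends one question to each
of $k=k(n)$ provers, reads their answers, and accepts or rejects. Let $\NS[k]$ be
the class of languages having such a verifier whose game has value at least $c$
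on members and at most $s$ on non-members, where $c-s\ge1/\mathrm{poly}(n)$. We
assume that $k$ is polynomially bounded and that $k,c,s$ are computable in time
polynomial in $n$.

It is known that $\NS[2]=\mathrm{PSPACE}$. The lower bound is due to Ito,
Kobayashi and Matsumoto \cite{IKM} and the upper bound to Ito \cite{Ito}. Kalai,
Raz and Rothblum \cite{KRR} showed that polynomially many provers give EXP. The
closest result in between is that of Holden and Kalai \cite{HK}. They keep
$O(\sqrt{\log n})$ provers within PSPACE, provided that the soundness error $s$
is sufficiently small, exponentially in $k^2$. This cannot in general be arranged
by parallel repetition, which may fail to lower the value when there are three
provers \cite{HY}. To our knowledge, no bound better than EXP was known for three
provers with a small constant gap.

Let $\Alt[t]$ be the class of languages accepted by alternating machines in
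polynomial space and, simultaneously, time $t(n)\cdot\mathrm{poly}(n)$. By
\cite{CKS}, $\Alt[1]=\mathrm{PSPACE}$ and
$\Alt[2^{\mathrm{poly}(n)}]=\mathrm{EXP}$.

\begin{theorem}[The Power of Non-signaling Provers]\label{main}
For every $k=k(n)\ge1$ as above:
\begin{enumerate}
\item $\NS[k]\subseteq\Alt[n^{O(k^2)}]$.
\item $\Alt[n^k]\subseteq\NS[2(2k+1)^2]$, with $c=1$ and $s=1-1/(8k+4)$.
\end{enumerate}
In particular $\NS[k]=\mathrm{PSPACE}$ for every constant $k\ge2$, and
polylogarithmically many provers give exactly
$\Alt[2^{\mathrm{polylog}(n)}]$.
\end{theorem}

For the upper bound we shall replace the provers by a single player with perfect
recall, who faces an opponent trying to catch her signaling. So we first look at
games of that kind.

A {\em timed game} with $r$ moves is a finite game tree for two players and
chance in which every play contains exactly $r$ moves of the players, and the
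$j$th of these always belongs to the same player. The nodes for each move are
partitioned into information sets. We require perfect recall: all nodes of an
information set have the same sequence of earlier information sets and actions of
the mover. Chance moves of probability zero are discarded. A behavior strategy
assigns a distribution on actions to each information set of a player, and a
profile is a pair of behavior strategies. We write $u(p)$ for the expectation of
a payoff function $u$ under the profile $p$.

The next lemma splits regret over information sets, as in \cite{ZJBP}. The
obstacle to doing this quickly is that the probability of reaching an information
set changes as the opponent learns. We remove it by letting earlier moves learn
on a slower time scale. Nested multiplicative weights appear in \cite{GW}, and
multiple time scales are used for swap regret in \cite{DDFG,PRu}.

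\begin{lemma}\label{regret}
Consider a timed game with $r$ moves and at most $N\ge2$ actions at each move.
Let $1/\varepsilon\ge2$ be an integer and $T\ge\varepsilon^{-2}\ln N$ an integer.
There is a procedure with $T^r$ stages which at stage $t$ produces a profile
$p^t$, giving each action probability at least $\varepsilon/N$, and then receives
arbitrary payoff functions $u_1^t,u_2^t$ with values in $[0,1]$. For each player
$i$ and each behavior strategy $q$ of that player it guarantees
\[ \avg_t\big(u_i^t(q,p^t_{-i})-u_i^t(p^t)\big)\le5r\varepsilon . \]
\end{lemma}

\begin{proof}
We use the following standard fact \cite{AHK}. Given gains $g_s(a)\in[0,1]$ for
$s=1,\dots,T$, play $a$ at step $s$ with probability proportional to
$\prod_{s'<s}(1+\varepsilon g_{s'}(a))$. Then no fixed distribution has an
average gain larger by more than $2\varepsilon$. If we use gains known only to
within $\varepsilon$, and play uniformly with probability $\varepsilon$, the
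bound becomes $5\varepsilon$. Call this the basic rule.

For an information set $h$, let $Q^t(h,a)$ be the expectation under $p^t$ of the
mover's payoff at stage $t$, conditional on reaching $h$ and choosing $a$. Index
the stages by $t=(t_1,\dots,t_r)\in[T]^r$ in lexicographic order. For every
information set $h$ of move $j$, start a new run of the basic rule whenever
$(t_1,\dots,t_{j-1})$ changes. Step $s$ of this run lasts through all stages
beginning with $(t_1,\dots,t_{j-1},s)$, and its gains are the averages of
$Q^t(h,\cdot)$ over these stages. Thus the behavior at move $j$ depends only on
$t_1,\dots,t_j$.

Now pass from $p^t_i$ to $q$ one move at a time, earliest move first. The change
at move $j$ increases the payoff by
\begin{equation}\label{hybrid}
\sum_h\lambda^t(h)\sum_a\big(q(a\mid h)-p^t(a\mid h)\big)Q^t(h,a),
\end{equation}
where $h$ runs through the information sets of move $j$ and $\lambda^t(h)$ is the
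probability of reaching $h$ under $(q,p^t_{-i})$. Here we use perfect recall: the
conditional distribution on the nodes of $h$ does not depend on the mover's own
earlier behavior.

The numbers $\lambda^t(h)$ sum to $1$ and depend only on $t_1,\dots,t_{j-1}$. So
they stay constant during each run of the basic rule at move $j$, and the average
of (\ref{hybrid}) over that run is at most $5\varepsilon$. Averaging over the runs
and summing over $j$ finishes the proof.
\end{proof}

By an algorithm of {\em parallel time} $d$ on inputs of size $N$ we mean Boolean
circuits of depth $d$ and size polynomial in $N$ and $d$, constructible in space
logarithmic in their size. In the procedure we approximate each $Q^t(h,a)$ by a
multiple of $\varepsilon$, and only these approximations are passed on to later
stages. So payoffs are needed only to within $\varepsilon/2$, and there is no
accumulation of errors. A stage consists of iterated sums, products and quotients
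of rationals, and takes polylogarithmic depth.

We shall also use the following standard observation. Suppose $N$ and $d$ are at
most $2^{\mathrm{poly}(n)}$, and the bits of the input are computable in space
$\mathrm{poly}(n)$. Then the bits of the output are in $\Alt[d]$. An alternating
machine walks down from the output gate, and decides wires and input bits in
alternating polynomial time.

The lemma already settles a problem about games of imperfect information. In a
{\em refereed game} a probabilistic polynomial time referee exchanges private
messages with two competing players, and the player who is right about the input
must be able to win with probability at least $2/3$. Feige and Kilian \cite{FK}
showed that one round gives PSPACE and that polynomially many rounds give EXP.
They left open the case of a constant number of rounds. Gutoski and Wu \cite{GW}
treated referees who finish with one player before turning to the other.

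\begin{theorem}
The value of a zero-sum timed game of size $N$, with $r$ moves and payoffs in
$[0,1]$, can be approximated within $\delta$ in parallel time
$(r\log N/\delta)^{O(r)}$. Hence refereed games with any constant positive number
of rounds accept exactly {\rm PSPACE}.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{regret} with payoffs $u$ and $1-u$ at every stage. By perfect
recall both players have optimal behavior strategies. Taking these for $q$ shows
that $\avg_t u(p^t)$ is within $5r\varepsilon$ of the value. A refereed game is a
timed game of exponential size with two moves per round, so it lies in $\Alt[1]$
when the number of rounds is constant. The converse is in \cite{FK}.
\end{proof}

We return to prefixes. We may assume that every $I_j$ is nonempty, by adding a
question with only one possible value that is visible to all answers. Write
$\ip wf$ for the sum of $wf$ over all arguments.

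\begin{definition}
Let $\sigma$ be an ordering of a set $U\subseteq[k]$. An {\em examiner} for
$\sigma$ asks the questions $x_U$ in this order, and is shown $y_S$ after each
initial segment $S$. He draws each question from a distribution that may depend
on all he has seen. We identify him with the function $w(x_U,y_U)$ which is the
product of the probabilities of his choices. For a function $b(x_U,y_U)\ge0$, let
$\|b\|$ be the maximum of $\ip wb$ over all orderings of $U$ and all examiners.

If $U=[k]$, a strategy is {\em $\sigma$-causal} if for every initial segment $S$
of $\sigma$ the distribution of $y_S$ depends only on $x_S$.
\end{definition}

The $\sigma$-causal strategies are those that can be played against an examiner
for $\sigma$, one answer after another. They form a convex set containing all
non-signaling strategies, and
\begin{equation}\label{one}
\ip wd=1\quad\text{if $w$ is an examiner for $\sigma$ and $d$ is
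$\sigma$-causal.}
\end{equation}
By the chain rule, every strictly positive distribution on the pairs $(x,y)$ is
the product of an examiner for $\sigma$ and a $\sigma$-causal strategy.

The following approximate converse of (\ref{one}) has a loss that does not depend
on the ranges of the variables. Like the rounding in \cite{HK}, it lets some
provers give up.

\begin{lemma}\label{round}
Let $f(x,y)\ge0$, and suppose $1-\eta\le\ip wf\le1$ for every examiner $w$ for
every ordering of $[k]$. Then $f\le(1+k^k\eta)P$ for some non-signaling strategy
$P$.
\end{lemma}

\begin{proof}
We may assume $f\ne0$. For a function $b$ of $x$ and $y_U$, and $S\subseteq U$,
let $b\dn S$ be obtained by summing over the answers not in $y_S$. If $b\ge0$
depends only on $(x_U,y_U)$, then
\begin{equation}\label{ext}
\Big\|\max_{x_{U\setminus S}}b\dn S\Big\|\le\|b\|,
\end{equation}
because an examiner who has finished with $S$ can go on by asking the maximizing
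questions.

Let $M_U$ and $m_U$ be the maximum and the minimum of $f\dn U$ over the questions
outside $U$. Continuing an examiner by the maximizing and by the minimizing
questions, we see that $\|M_U-m_U\|\le\eta$. By downward induction define
functions of $(x_S,y_S)$:
\[ e_S=\sum_{U\supsetneq S}\ \max_{x_{U\setminus S}}b_U\dn S,\qquad
   b_S=M_S-m_S+e_S,\qquad P_S=M_S+e_S . \]
Then $b_{[k]}=0$, and (\ref{ext}) gives
$\|b_S\|\le\eta+\sum_{U\supsetneq S}\|b_U\|$. Hence $\|b_S\|$ is at most $\eta$
times the number of chains from $S$ to $[k]$, and this number is at most $k^k$.
In particular $0<P_\emptyset\le1+k^k\eta$.

Put
\[ R_S(x,y_S)=\sum_{U\supseteq S}(-1)^{|U\setminus S|}\,P_U\dn S . \]
We have $R_{[k]}=f$. For $S\ne[k]$ the signs sum to zero, so we may replace each
$P_U$ by $P_U-f\dn U$, which lies between $e_U$ and $b_U$. Therefore
\[ R_S\ge e_S-\sum_{U\supsetneq S}b_U\dn S\ge0 . \]
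For $S_0\subseteq J\subseteq[k]$ we have
\begin{equation}\label{mobius}
\sum_{S:\,S\cap J=S_0}R_S\dn S_0
 =\sum_{S_0\subseteq U\subseteq J}(-1)^{|U\setminus S_0|}\,P_U\dn S_0 ,
\end{equation}
since the terms with $U\not\subseteq J$ cancel. With $J=\emptyset$ this says that
for each $x$ the total mass of the functions $R_S$ is $P_\emptyset$.

Define $P$ as follows. Given $x$, choose $(S,y_S)$ with probability
$R_S(x,y_S)/P_\emptyset$, and give the remaining answers fixed default values.
Then $P\ge f/P_\emptyset$. The tuple $y_J$ is determined by $S\cap J$ and
$y_{S\cap J}$, and by (\ref{mobius}) their distribution depends only on $x_J$. So
$P$ is non-signaling.
\end{proof}

\begin{theorem}\label{approx}
The value of a game over a prefix with $k$ questions, given by a table of size
$N$, can be approximated within $\delta$ in parallel time
$(k^k\log N/\delta)^{O(k)}$.
\end{theorem}

\begin{proof}
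Let $K=k!$ and $L=k^kK+1$. We form a timed game with $r=2k+1$ moves. Chance picks
an ordering $\sigma$ of $[k]$ uniformly. Independently it picks $\tau$ uniformly
from the $K$ orderings and an extra symbol $*$. The universal player asks the
questions in the order $\sigma$, and after each one the existential player gives
the answers that have become due. At the end he decides whether to {\em
challenge}. If $\tau=*$, his moves are ignored and the questions are instead
drawn from $\pi$. He sees all previous moves. She sees only $\sigma$, the
questions asked so far and her own answers.

Run the procedure of Lemma~\ref{regret}. We describe the payoffs at one stage and
omit the index $t$. Her behavior amounts to a $\sigma$-causal strategy $d_\sigma$
for each $\sigma$. For an ordering $\tau$, let $W_{\sigma\tau}(x,y)$ be the
product of his probabilities of asking $x$ and challenging when the answers are
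$y$. The probability of $(x,y)$ together with a challenge, given $\tau$, is
\[ \mu_\tau=\avg_\sigma W_{\sigma\tau}d_\sigma . \]
We factor it {\em in the order $\tau$}:
\[ \mu_\tau=Z_\tau v_\tau s_\tau , \]
where $Z_\tau\le1$ is its total mass, $v_\tau$ is an examiner for $\tau$, and
$s_\tau$ is $\tau$-causal. Put $\ell_{\sigma\tau}=\ln(d_\sigma/s_\tau)$. Both
$d_\sigma$ and $s_\tau\ge\mu_\tau$ lie between $(\varepsilon/N)^r$ and $1$, so
$|\ell_{\sigma\tau}|\le B$ with $B=r\ln(N/\varepsilon)$.

If $\tau=*$, she receives $V(x,y)$. If $\tau\ne*$ and he challenges, he receives
$\ell_{\sigma\tau}(x,y)$ and she pays $L(\ell_{\sigma\tau}(x,y)+1)$. All other
payoffs are zero. Multiply all expectations by $K+1$. Then his expected payoff is
$D$ and hers is $A-L(D+Z)$, where
\[ A=\avg_\sigma\ip{\pi V}{d_\sigma},\qquad
   D=\avg_\sigma\sum_\tau\ip{W_{\sigma\tau}}{d_\sigma\ell_{\sigma\tau}},\qquad
   Z=\sum_\tau Z_\tau , \]
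and $\tau$ now runs through orderings only. After rescaling the payoffs to
$[0,1]$, Lemma~\ref{regret} says that neither player gains on average more than
\[ \rho=10r\varepsilon(K+1)L(B+1) \]
by using one fixed strategy throughout, the payoff functions being left as they
are. Let a bar denote the average over the stages. We claim that
\begin{equation}\label{goal}
\omega-\rho\ \le\ \bar A-L\bar D\ \le\ \omega+L\rho .
\end{equation}

For the first inequality, let her use an optimal non-signaling strategy $P^*$.
She can do so for every $\sigma$. From $\ln a+1\le a$ and (\ref{one}) we get
\[ \avg_\sigma\ip{W_{\sigma\tau}}{P^*(\ell_{\sigma\tau}+1)}
   \le\ip{\mu_\tau/s_\tau}{P^*}=Z_\tau\ip{v_\tau}{P^*}=Z_\tau , \]
because $P^*$ is also $\tau$-causal. So she would receive at least $\omega-LZ$ at
each stage. Hence $\omega-L\bar Z\le\bar A-L(\bar D+\bar Z)+\rho$, as required.

For the second inequality, let $\Delta_{\sigma\tau}$ be the maximum of
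$\ip w{(\bar d_\sigma-\bar s_\tau)_+}$ over the examiners $w$ for $\sigma$, where
the subscript denotes the positive part. Put
$\Delta=\avg_\sigma\sum_\tau\Delta_{\sigma\tau}$. Let him use the maximizing
examiners and challenge exactly when $\bar d_\sigma>\bar s_\tau$. Since
$d\ln(d/s)\ge d-s$, he would receive at least $\Delta$ on average. Thus
\begin{equation}\label{delta}
\Delta\le\bar D+\rho .
\end{equation}

Now let $f=\min_\tau\bar s_\tau$. For every $\sigma$ we have
\begin{equation}\label{sandwich}
\bar d_\sigma-\sum_\tau(\bar d_\sigma-\bar s_\tau)_+\ \le\ f\ \le\ \bar s_\sigma .
\end{equation}
Both $\bar d_\sigma$ and $\bar s_\sigma$ are $\sigma$-causal. By (\ref{one}), $f$
satisfies the hypothesis of Lemma~\ref{round} with $\eta=K\Delta$, and therefore
$\ip{\pi V}f\le\omega+k^kK\Delta$. The distribution $\pi$ is itself an examiner
for every $\sigma$, so (\ref{sandwich}) also gives
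\[ \bar A\le\ip{\pi V}f+\Delta\le\omega+L\Delta . \]
Together with (\ref{delta}) this proves (\ref{goal}).

We can make $L\rho\le\delta/2$ with
$1/\varepsilon=(k^k\log N/\delta)^{O(1)}$. The timed game has size polynomial in
$N$ and $K$. The payoffs of a stage are given by conditional probabilities and
logarithms, and can be approximated in polylogarithmic depth. There are
$T^{2k+1}$ stages, after which we output $\bar A-L\bar D$ to within $\delta/2$.
\end{proof}

The game of a polynomial time verifier has a table of size
$2^{\mathrm{poly}(n)}$ whose entries are computable in polynomial space. Since
$k$ and $1/(c-s)$ are polynomially bounded, the parallel time in
Theorem~\ref{approx} is $n^{O(k^2)}$. This proves the first part of
Theorem~\ref{main}. It also answers our question about approximate truth:

\begin{corollary}
For every fixed sentence, the value determined by a finite structure and a
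distribution on questions can be approximated in {\rm NC} to within any inverse
polylogarithmic error. So, unless ${\rm P}={\rm NC}$, telling value $1$ from
value at most $1-\delta$ is not {\rm P}-hard for any sentence and any fixed
$\delta>0$.
\end{corollary}

It remains to show that the exponent has to grow with the number of provers, in
the sense of the second part of Theorem~\ref{main}. We again question a strategy
adaptively, this time inside the soundness argument. The search through a
computation by means of secret points on curves follows \cite{FK}. We also use
the degree reduction of Shen \cite{Shen}, certificates of vanishing as in
\cite{BS}, and the grid argument of Rubinfeld and Sudan \cite{RS}. Low degree
tests were analyzed against non-signaling provers in \cite{KRR}.

\begin{proof}[Proof of Theorem~\ref{main}, second part]
Fix an alternating machine for a language in $\Alt[n^k]$, and an input. Let $\F$
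be a field of characteristic $2$ and size $2^{\mathrm{poly}(n)}$, large enough
for the estimates below.

{\em The computation.} We may assume that the machine has one tape and that each
configuration $p\in\{0,1\}^m$ has two successors $s_0p,s_1p$, where
$m=\mathrm{poly}(n)$. In the usual cell by cell coding, the successor maps and
the indicators $\mathrm{acc},\mathrm{ex},\mathrm{un}$ of accepting, existential
and universal configurations are given by polynomials of constant degree. For a
polynomial $C$ on $\F^m$ and $1\le i\le m$ put
\begin{align*}
O_0C(p)&=\mathrm{acc}(p)+\mathrm{ex}(p)\big(C(s_0p)+C(s_1p)\big)
 +\big(\mathrm{un}(p)-\mathrm{ex}(p)\big)C(s_0p)C(s_1p),\\
O_iC(p)&=(1-p_i)\,C(p[i:=0])+p_i\,C(p[i:=1]).
\end{align*}
The operator $O_0$ performs one step of the inductive definition of acceptance.
The operator $O_i$ keeps the values on $\{0,1\}^m$ and lowers the degree in $p_i$
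to at most one. Define $C_t=(C_t^0,\dots,C_t^m)$ by $C_0=0$ and
$C_{t+1}^i=O_iC_t^{i-1}$, with upper indices modulo $m+1$. Every $C_t^m$ is
multilinear, so all these polynomials have degree $O(m)$. The recursion has the
form
\[ C_{t+1}(p)=G_p\big(C_t(q_1(p)),\dots,C_t(q_l(p))\big), \]
where $l=2m+2$, the map $G_p$ has degree at most two, and $G_p$ and the points
$q_a(p)$ are computable from $p$ in polynomial time. Choose $b=\mathrm{poly}(n)$
so that $\lfloor b^k/(m+1)\rfloor$ exceeds the running time. If $p^0$ is the
initial configuration, the machine accepts if and only if $C^m_{b^k}(p^0)=1$.

{\em States.} Fix distinct $\beta_0,\dots,\beta_l\in\F$. A {\em seed} consists of
independent uniform points $p^1,p^2\in\F^m$ and
$\alpha_1,\alpha_2\in\F\setminus\{\beta_0,\dots,\beta_l\}$. For $\nu=1,2$ let
$\gamma_\nu:\F\to\F^m$ be the curve of degree at most $l+1$ with
\[ \gamma_\nu(\beta_0)=p^0,\qquad
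   \gamma_\nu(\beta_a)=q_a(p^{3-\nu})\quad(1\le a\le l),\qquad
   \gamma_\nu(\alpha_\nu)=p^\nu . \]
Since $p^\nu$ is uniform, $\gamma_\nu$ is independent of $\alpha_\nu$.

Let $e=O(m^2)$ bound the degrees of all $C_t\circ\gamma_\nu$. A {\em state} is a
pair $S=(S_1,S_2)$ of polynomial maps $\F\to\F^{m+1}$ of degree at most $e$,
given by their coefficients. The {\em true} state at time $t$ is
$(C_t\circ\gamma_1,C_t\circ\gamma_2)$. Call $S$ {\em accepting} if the last
coordinate of $S_1(\beta_0)$ is $1$. Say that $S'$ {\em follows} $S$ if
\[ S'_\nu(\alpha_\nu)=G_{p^\nu}\big(S_{3-\nu}(\beta_1),\dots,S_{3-\nu}(\beta_l)\big)
   \qquad(\nu=1,2). \]
Each true state follows the preceding one.

{\em Lists.} Write $t<b^k$ in base $b$ with digits $t_1,\dots,t_k$. For
$1\le h\le k$ let $\Lambda_h[0],\dots,\Lambda_h[b]$ be the true states at the
times
\[ \sum_{h'<h}t_{h'}b^{k-h'}+a\,b^{k-h},\qquad a=0,\dots,b . \]
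Code the digit $0$ by the zero vector of $\F^{b-1}$ and the other digits by the
unit vectors. This gives $t$ a code $\hat t\in(\F^{b-1})^k$. Every function of
$t$ extends uniquely to a function of $z=(z_1,\dots,z_k)\in(\F^{b-1})^k$ that is
affine in each block $z_h$. The extension $\Lambda_h(z)$ depends only on
$z_1,\dots,z_{h-1}$, so it has degree at most $k-1$. Let $\chi_a(z_h)$ extend the
indicator of $t_h=a$, and put
\[ \Lambda_h^-=\sum_{a<b}\chi_a(z_h)\Lambda_h[a],\qquad
   \Lambda_h^+=\sum_{a<b}\chi_a(z_h)\Lambda_h[a+1]. \]
Let $\Phi(z,\Lambda)=0$ be the system of polynomial equations saying:
\begin{enumerate}
\item $\Lambda_1[0]=0$, and $\Lambda_1[b]$ is accepting.
\item $\Lambda_{h+1}[0]=\Lambda_h^-$ and $\Lambda_{h+1}[b]=\Lambda_h^+$ for $h<k$.
\item $\Lambda_k^+$ follows $\Lambda_k^-$.
\end{enumerate}
If $z$ is affine and $\Lambda$ has degree at most $k-1$ in some variables, then
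$\Phi$ has degree at most $2k$ in them.

Let $g$ run through the polynomials $z_{h,a}z_{h,a'}$ with $a\ne a'$ and
$z_{h,a}^2-z_{h,a}$. They vanish on all codes, and division by them leaves a
remainder that is affine in each block. If the machine accepts, then
$\Phi(z,\Lambda(z))$ vanishes on all codes, so its remainder is zero. In this
case there are vectors $H_g(z)$ of polynomials of degree at most $2k-2$ with
\begin{equation}\label{cert}
\Phi(z,\Lambda)=\sum_g g(z)H_g .
\end{equation}

{\em The verifier.} Fix a set $J$ of $2k+1$ nonzero elements of $\F$. There is a
{\em site} for each $(i,j)\in J\times(J\cup\{0\})$. To query a site at $z$ is to
ask it for $\Lambda(z)$ and $H(z)$. A site with $j\ne0$ is one prover, who
receives the seed and $z$. A site $(i,0)$ consists of $2k+1$ provers. One of them
receives the seed and $z$ and returns $H$. The others are indexed by $(\nu,h)$.
The prover $(\nu,h)$ receives only $\gamma_\nu$ and $z_1,\dots,z_{h-1}$, and
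returns the $\nu$th components of the states in $\Lambda_h$. There are
$2(2k+1)^2$ provers, and all messages have polynomial length.

The verifier draws a seed and independent uniform $z,z'$, and performs one of the
following $4k+2$ tests, chosen uniformly.
\begin{itemize}
\item Column $i\in J$: query $(i,j)$ at $z+jz'$ for all $j\in J\cup\{0\}$.
\item Row $j\in J$: query $(i,j)$ at $z+iz'$ for all $i\in J$.
\end{itemize}
The other provers get dummy questions. He checks that, as functions of the
running index, $\Lambda$ has degree at most $k-1$ and $H$ has degree at most
$2k-2$. In a column test he also checks (\ref{cert}) at the site $(i,0)$. If the
machine accepts, honest provers always pass.

{\em Soundness.} Suppose the machine rejects, and let $P$ be a non-signaling
strategy. We question every prover once, in the following experiment. Draw a seed
and independent uniform $\xi,\xi',\xi''\in(\F^{b-1})^k$. The site $(i,j)$ will be
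queried at
\[ z(i,j)=\hat t+i\xi+j\xi'+ij\xi'', \]
where the digits of $t$ are chosen as we go. Once $t_1,\dots,t_{h-1}$ are known,
we can question the provers $(\nu,h)$ of all sites $(i,0)$. We interpolate their
answers by a polynomial in $i$ of degree at most $2k$, and let $\tilde\Lambda_h$
be its value at $0$. Let $t_h$ be the least $a$ such that $\tilde\Lambda_h[a]$ is
the true state for its time and $\tilde\Lambda_h[a+1]$ is not, or $0$ if there is
no such $a$. After $k$ such steps we question the remaining provers.

Each row and each column of this experiment has the same distribution as the
corresponding test. For column $i$, the block $z_h(i,0)$ is uniform given
everything used up to the choice of $t_h$, because $\xi_h$ has not yet been used.
So we may as well draw $z=z(i,0)$ and $z'=\xi'+i\xi''$ at the outset, and solve
for $\xi_h$ and $\xi'$ when they are needed. For row $j$ we likewise draw
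$z=\hat t+j\xi'$ and $z'=\xi+j\xi''$ at the outset and solve for $\xi',\xi''$. In
both cases the provers of the test have their questions fixed in advance. Their
answers then have the distribution prescribed by $P$. To see this, sum out the
answers of the other provers, starting with the one questioned last. As $P$ is
non-signaling, each summation removes that prover's question too.

Suppose that all rows and columns pass. By the column tests, the answer at
$(i,0)$ is a linear combination of the answers at $(i,j)$, $j\in J$, with
coefficients independent of $i$. By the row tests, the answers at the sites
$(i,0)$ therefore obey the degree bounds as functions of $i$. The two sides of
(\ref{cert}) are then polynomials in $i$ of degree at most $2k$ that agree on
$J$. Setting $i=0$ gives $\Phi(\hat t,\tilde\Lambda)=0$.

It follows that $\tilde\Lambda_1$ begins with a true state and ends with an
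accepting, hence false, state. By the choice of the digits, every
$\tilde\Lambda_h$ begins with a true state and ends with a false one. So
$\tilde\Lambda_k[t_k+1]$ is false but follows the true state at time $t$. Thus
the following event occurs:
\begin{quote}
For some $\nu$, the $\nu$th component of $\tilde\Lambda_k[t_k+1]$ differs from
$C_{t+1}\circ\gamma_\nu$ but agrees with it at $\alpha_\nu$.
\end{quote}

To bound its probability, first prescribe the digits of $t$ in advance. The
questions to the provers $(\nu,k)$ then depend only on $\gamma_\nu$ and $\xi$.
Since $P$ is non-signaling, their answers and $\gamma_\nu$ are jointly
independent of $\alpha_\nu$, and the event has probability at most
$2e/(|\F|-l-1)$. An outcome of the adaptive experiment that leads to $t$ has the
same probability as it has when $t$ is prescribed. Summing over $t$, the event
has probability at most $2eb^k/(|\F|-l-1)$, which is at most $1/2$ for large
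enough $\F$.

Hence the failure probabilities of the $4k+2$ tests add up to at least $1/2$, and
the verifier rejects with probability at least $1/(8k+4)$.
\end{proof}

\medskip\noindent{\bf Remark. } Repeating this protocol $O(k)$ times with fresh
provers gives soundness error $1/2$ with $O(k^3)$ provers, since a strategy stays
non-signaling when we condition on the questions and answers of some of its
provers. So the relation between provers and alternating time holds for constant
gaps as well. For unbounded $k$ we do not claim that $\NS[k]$ differs from
PSPACE, which would separate PSPACE from EXP. What follows is that equality would
put $\Alt[t]$ inside PSPACE for some superpolynomial $t$.

\medskip
Theorem~\ref{main} places $k$ provers between alternating time
$n^{\Omega(\sqrt k)}$ and $n^{O(k^2)}$, and we have not closed this gap.

\medskip\noindent{\bf Problem:\ }Determine the exponent of alternating time that
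corresponds to $k$ non-signaling provers.

\end{document}
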